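\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Ht}{\mathrm{ht}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cl}{F^{\times}\backslash\A^{\times}}

\begin{document}

\title{The sixth moment of twisted $GL(2)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the sixth moment of the twists of a fixed $GL(2)$ cusp form, with Weyl strength, for characters of smooth conductor, and in particular for powers of a fixed prime. The same strength is reached for every modulus $q$ if the average includes a segment of length $q^{1/2}$ of the critical line. The results hold over any number field, as do the corresponding bounds for the twelfth moment of Hecke $L$-functions. They rest on a large sieve inequality for translated torus periods.
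\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a fixed cuspidal newform, holomorphic or Maa{\ss}, of any level and nebentypus. We would like to know how often the twists $L(1/2+it,f\otimes\chi)$ can be large. In the $t$-aspect the classical answer is Jutila's estimate
\begin{equation}\label{jutila}
\int_0^T |L(1/2+it,f)|^6\,dt\ll T^{2+\eps},
\end{equation}
see \cite{Ju} for level one and \cite{PC} for holomorphic forms of arbitrary level. It is the counterpart of Heath-Brown's bound $T^{2+\eps}$ for the twelfth moment of the zeta-function \cite{HB}. Both contain the Weyl bound, and show in addition that values of nearly this size are very rare.

Heath-Brown's theorem has been carried over to the $q$-aspect by Nunes \cite{Nu} for smooth squarefree moduli, and by Mili\'cevi\'c and White \cite{MW} for powers of an odd prime. Problem 12 of the list \cite{HKNM} asks for analogous bounds for the sixth moment of $L(1/2,f\otimes\chi)$. The target is $q^{2+\eps}$. The second moment together with the Burgess bound gives $q^{5/2+\eps}$, and the Weyl bound, where it is available \cite{BM}, improves this only to $q^{7/3+\eps}$. The following theorem answers the question for both classes of moduli.

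\begin{theorem}\label{thm1}
Let $q\geq 2$ be an integer with largest prime factor $P$, and let $T\geq 1$. With the sums running over primitive characters,
\begin{align}
\sideset{}{^*}\sum_{\chi \bmod q}|L(1/2,f\otimes\chi)|^6&\ll P q^{2+\eps},\label{qaspect}\\
\sideset{}{^*}\sum_{\chi \bmod q}\int_{-T}^T|L(1/2+it,f\otimes\chi)|^6\,dt&\ll (qT)^{\eps}(q^2T^2+q^3).\label{hybrid}
\end{align}
The same bounds hold with $L(s,\chi)^2$ in place of $L(s,f\otimes\chi)$.
\end{theorem}

Thus \eqref{hybrid} has Weyl strength for \emph{every} modulus as soon as $T\geq q^{1/2}$. For the twelfth moment of Dirichlet $L$-functions, Meurman \cite{Me} obtained $q^3T^2(qT)^{\eps}$, and Jutila and Motohashi \cite{JM} reached $(qT)^{2+\eps}$ on average over $q$. The last assertion of the theorem also contains the twelfth moment bounds of \cite{Nu} and \cite{MW}. A common generalization of these, and a hybrid version, were asked for in \cite[\S 1]{MW}. For Dirichlet $L$-functions modulo powers of a fixed odd prime, Miao and Zhang \cite{MZ} have recently gone slightly below the exponent $2$, and we do not recover that saving. We also stress that \eqref{qaspect} is trivial for prime $q$, and we do not settle this case.

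Theorem \ref{thm1} is the case $F=\mathbb{Q}$ of a result over an arbitrary number field $F$ with adele ring $\A$. A character will mean a unitary character $\chi$ of $\Cl$. For $v\mid\infty$ write $\chi_v(e^x)=\exp(i\Re(\alpha x))$ with $\alpha, x\in F_v$, and put $C_v(\chi)=1+|\alpha|_v$, where $|\cdot|_v$ is the normalized absolute value. Given an integral ideal $\q$ and numbers $T_v\geq1$ for $v\mid\infty$, we set
\[
T=\prod_{v\mid\infty}T_v,\qquad C=T\,\N\q .
\]
Let $\mathcal{X}$ be the set of characters of conductor dividing $\q$ with $C_v(\chi)\leq 2T_v$ for all $v\mid\infty$. Let $\mathcal{X}^*$ be the subset on which the conductor equals $\q$ and $C_v(\chi)\geq T_v$ for all $v\mid\infty$. A set of characters is \emph{well-spaced} if no two of its members have quotient $|\cdot|^{it}$ with $0<|t|<1$. A well-spaced subset of $\mathcal{X}$ has $O(C)$ elements. Finally, fix a unitary cuspidal automorphic representation $\pi$ of $GL_2(\A)$, and let
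\[
\mathcal{L}(\chi)=L(1/2,\pi\otimes\chi)\qquad\text{or}\qquad \mathcal{L}(\chi)=L(1/2,\chi)^2 .
\]

\begin{theorem}\label{thm2}
Let $P\geq1$ and $\q=\q_0\q_1$, where all prime factors of $\q_1$ have norm at most $P$. Then every well-spaced set $\mathcal{R}\subset\mathcal{X}$ satisfies
\[
\sum_{\chi\in\mathcal{R}}|\mathcal{L}(\chi)|^6\ll C^{\eps}\Bigl(\Bigl(1+\frac PT\Bigr)C^2+(\N\q_0)^3\Bigr),
\]
with a constant depending on $F$, $\pi$ and $\eps$ alone.
\end{theorem}

Sums over well-spaced sets control integrals over $t$, since one may pick a maximum in every second unit interval. For instance, if $F$ has degree $d$, then $\int_0^U|\zeta_F(1/2+it)|^{12}dt\ll U^{2d+\eps}$ for $U\geq1$.

We deduce Theorem \ref{thm2} from an inequality of Hal\'asz--Montgomery type. Call a real number $M$ a \emph{divisor of $C$} if $M=M_\infty\N\mathfrak{d}$ with $\mathfrak{d}\mid\q$ and $1\leq M_\infty\leq T$.

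\begin{theorem}\label{thm3}
Let $\mathcal{R}\subset\mathcal{X}^*$ be a well-spaced set of $R$ characters, and let $M$ be a divisor of $C$. Then
\[
\sum_{\chi\in\mathcal{R}}|\mathcal{L}(\chi)|^2\ll C^{\eps}\min\Bigl(C,\ \frac CM+R\,(CM)^{1/2}\Bigr).
\]
\end{theorem}

For $R=1$ this gives $L(1/2,\pi\otimes\chi)\ll C^{1/3+\eps}$ whenever $C$ has a divisor of size $C^{1/3}$. Instances of this bound are due to Good \cite{Go} and Blomer--Mili\'cevi\'c \cite{BM}; see also \cite{MS,GLuQ} over $\mathbb{Q}$, and \cite{GLiQ} over imaginary quadratic fields of class number one. For unrestricted $\chi$ one has Yang's exponent $3/8$ \cite{Ya}.

Theorem \ref{thm3} comes in turn from a statement about periods. Put $G=GL_2$, $a(y)=\left(\begin{smallmatrix}y&\\&1\end{smallmatrix}\right)$ and $n(x)=\left(\begin{smallmatrix}1&x\\&1\end{smallmatrix}\right)$. The height of $g\in G(\A)$ is
\[
\Ht(g)=\max_{\gamma\in G(F)}|\det g|\prod_v\|(0,1)\gamma g_v\|_v^{-2},\qquad \|(x,y)\|_v=\max(|x|_v,|y|_v).
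\]
It is bounded below. A smooth function $\varphi$ on $G(F)\backslash G(\A)$ will be called \emph{rapidly decreasing} if it is right invariant under a compact open subgroup of $G(\A_{\mathrm{fin}})$, and if $\varphi$ and all its right derivatives are $O_A(\Ht^{-A})$ for every $A\geq0$. Let $\mathfrak{D}$ be the different of $F$. Choose an idele $\tau$ whose finite part generates $(\q\mathfrak{D})^{-1}$, with $\tau_v=1$ at the finite places prime to $\q\mathfrak{D}$, and with $\tau_v>0$, $|\tau_v|_v=T_v$ for $v\mid\infty$. Define
\[
\mathcal{P}(\chi)=\int_{\Cl}\varphi(a(y)n(\tau))\chi(y)\,d^{\times}y .
\]

\begin{theorem}\label{thm4}
Let $\varphi$ be rapidly decreasing. For $\mathcal{R}$ and $M$ as in Theorem \ref{thm3},
\[
\sum_{\chi\in\mathcal{R}}|\mathcal{P}(\chi)|^2\ll_{\varphi,\eps} C^{\eps}\min\Bigl(1,\ \frac1M+R\Bigl(\frac MC\Bigr)^{1/2}\Bigr).
\]
\end{theorem}

The arguments of \cite{HB,Nu,MW} begin with a short second moment of a $GL(1)$ $L$-function. We work on the group instead. The orbit in $\mathcal{P}(\chi)$ has length about $C$. A further translation shrinks it to length $M$, at the price of making $\varphi$ rough in one direction only. We thicken the short orbit in the other directions and remove $\varphi$ by Cauchy--Schwarz. Each close return of the orbit to itself then contributes a correlation of $\chi(y)$ with $\chi'(\gamma(y))$ for a rational M\"obius map $\gamma$. These correlations can have degenerate critical points, a difficulty anticipated in \cite{MW}. However, the position of such a point depends only on $\gamma$, and not on the characters. We can therefore delete all of them from the orbit beforehand, and the deleted set has just the affordable measure $1/M$.

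Several ingredients are well known. The use of $\mathcal{P}(\chi)$ goes back to Sarnak \cite{Sa}, Venkatesh \cite{Ve} and Michel--Venkatesh \cite{MV}. Thickening an expanding orbit is a device of Margulis, and finding cancellation between its returns by an $L^2$-estimate is the idea behind Dolgopyat's method \cite{Do}. A different geometric route to a Weyl exponent was found in \cite{FFT}. The double cosets that appear are those of Jacquet's relative trace formula \cite{Ja}, which is applied to subconvexity in \cite{Ya}. The duality argument is the usual one for large values \cite{Mo}.

\section{Period formulae and large values}\label{sec2}

Here we fix notation, and reduce Theorem \ref{thm2} and the cuspidal case of Theorem \ref{thm3} to the later sections.

\subsection{Notation}
For finite $v$ let $\oo_v$ be the ring of integers of $F_v$ and $\p_v$ its maximal ideal, and put $K_v=G(\oo_v)$. We give $\oo_v$, $\oo_v^{\times}$ and $K_v$ measure $1$. The standard character $\psi=\prod\psi_v$ of $F\backslash\A$ is such that $\mathfrak{D}_v^{-1}$ is the largest ideal on which $\psi_v$ is trivial. The action of $G$ by M\"obius transformations is written $g(x)$.

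We fix a finite set $S_0$ of places, containing the archimedean places, those dividing $6\mathfrak{D}$, and those where the given $\pi$ or $\varphi$ is ramified. We put
\[
S=S_0\cup\{v\mid\q\},\qquad F_S=\prod_{v\in S}F_v,\qquad |x|_S=\prod_{v\in S}|x_v|_v .
\]
All local estimates will be uniform in $v$, and a product of bounded factors over $v\in S$ is $O(C^{\eps})$. The value of $\eps$ is not kept fixed, except in Section \ref{deduction}. The theorems are trivial for bounded $C$, so we take $C$ large.

\subsection{Local integrals}
For $v\in S$ and a function $W_v$ on $F_v^{\times}$ let
\[
I_v(s)=\int_{F_v^{\times}}W_v(y)\psi_v(\tau_vy)\chi_v(y)|y|_v^s\,d^{\times}y,\qquad I(s)=\prod_{v\in S}I_v(s).
\]
Let $\chi\in\mathcal{X}^*$. At finite $v$ we take $W_v=1_{\oo_v^{\times}}$. Then $I_v$ is a normalized Gau{\ss} sum, or equals $1$ if $v\nmid\q$, and $|I_v(0)|\geq(\N\q_v)^{-1/2}$. We also recall that
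\begin{equation}\label{gauss}
\int_{y_0\oo_v^{\times}}\psi_v(\tau_vy)\chi_v(y)\,d^{\times}y=0\qquad(v\mid\q,\ |y_0|_v\neq1).
\end{equation}

Now let $v\mid\infty$. If $T_v$ is large, the phase of $I_v(0)$ has exactly one critical point. It lies in a fixed annulus and is uniformly non-degenerate after division of the phase by $\tau_v$. For a fixed $W_v\in C_c^{\infty}(F_v^{\times})$ equal to $1$ on this annulus, stationary phase gives $|I_v(0)|\asymp T_v^{-1/2}$. If $T_v$ is bounded, then $(\tau_v,\chi_v)$ lies in a compact set, so one of finitely many $W_v\in C_c^{\infty}(F_v^{\times})$ gives $|I_v(0)|\gg1$. After splitting $\mathcal{R}$ into $O(1)$ parts we may thus assume that
\begin{equation}\label{Ilower}
|I(0)|\gg C^{-1/2}\qquad(\chi\in\mathcal{R}),
\end{equation}
with $(W_v)_{v\in S_0}$ taken from a fixed finite list.

\subsection{Cusp forms}
We use two facts from \cite{JL}. The Kirillov model of the smooth vectors of $\pi_v$ contains $C_c^{\infty}(F_v^{\times})$, and the integral of a factorizable cusp form over the torus unfolds to the product of the local Whittaker integrals. Let $\varphi\in\pi$ have Kirillov component $W_v$ at $v\in S_0$, and let it be the normalized spherical vector elsewhere. It is rapidly decreasing. By \eqref{gauss}, only units contribute to the local integral at $v\in S\setminus S_0$. Hence
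\[
\mathcal{P}(\chi)=c\,I(0)\,L^S(1/2,\pi\otimes\chi)
\]
with a fixed $c\neq0$, where $L^S$ omits the places in $S$. The omitted finite Euler factors equal $1$ outside $S_0$. In $S_0$ they are bounded, because $\pi_v$ is unitary and generic. In view of \eqref{Ilower}, Theorem \ref{thm4} implies Theorem \ref{thm3} for $\mathcal{L}(\chi)=L(1/2,\pi\otimes\chi)$. The other case is treated in Section \ref{sec4}.

\subsection{Deduction of Theorem \ref{thm2}}\label{deduction}
The set $\mathcal{X}$ is covered by $O(C^{\eps})$ sets of type $\mathcal{X}^*$, formed with divisors of $\q$ and with parameters $T'_v\leq T_v$. The asserted bound does not increase on passing to these. So let $\mathcal{R}\subset\mathcal{X}^*$, and put $y=1+P/T$.

For every $x\geq1$ there is a divisor $M$ of $C$ with
\begin{equation}\label{divisor}
\min(x/y,\ C/\N\q_0)\leq M\leq x .
\end{equation}
Indeed, choose $\mathfrak{d}\mid\q_1$ of maximal norm not exceeding $x$, and let $M=\min(x,T\,\N\mathfrak{d})$. Then \eqref{divisor} holds because either $\mathfrak{d}=\q_1$ or $P\,\N\mathfrak{d}>x$.

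By the first bound in Theorem \ref{thm3}, the characters with $|\mathcal{L}(\chi)|^4\leq C^{1+3\eps}$ contribute $O(C^{2+4\eps})$. The others fall into $O(\log C)$ ranges $V<|\mathcal{L}(\chi)|\leq2V$ with $V^4\geq C^{1+3\eps}$. Suppose that such a range contains $R$ characters, and take $x=V^4C^{-1-3\eps}$ in \eqref{divisor}. Then $C^{\eps}(CM)^{1/2}\leq V^2C^{-\eps/2}$, so the last term in Theorem \ref{thm3} is absorbed by the left side. We obtain
\[
RV^2\ll C^{1+\eps}/M\ll C^{4\eps}\bigl(yC^2V^{-4}+\N\q_0\bigr).
\]
If the first term dominates, then $RV^6\ll yC^{2+4\eps}$. Otherwise $RV^6\leq(RV^2)^3\ll C^{12\eps}(\N\q_0)^3$. This proves Theorem \ref{thm2}. Over $\mathbb{Q}$, the choice $\q_0=(1)$, $T=1$ gives \eqref{qaspect}, and the choice $\q_1=(1)$, $P=1$ gives \eqref{hybrid}.

\section{A mean value of torus periods}\label{sec3}

We now prove Theorem \ref{thm4}. Write $M=M_\infty\N\mathfrak{d}$. Let $\mu$ be an idele of norm $M$ whose finite part generates $\mathfrak{d}^{-1}$, with $\mu_v=1$ for finite $v\nmid\mathfrak{d}$, and with $\mu_v$ real and $1\leq\mu_v\leq\tau_v$ for $v\mid\infty$. Put
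\[
\eta=\mu/\tau,\qquad M_v=|\mu_v|_v\geq1,\qquad X_v=|\eta_v|_v^{-1}\geq1,\qquad X=\prod_vX_v\asymp C/M .
\]
For $z\in\A^{\times}$ let
\[
g_z=a(z)n(1)a(1/\mu)=\begin{pmatrix}z/\mu&z\\0&1\end{pmatrix},\qquad\text{so that}\quad g_z(x)=z(1+x/\mu).
\]
Looking at the two rows of this matrix, we see that
\begin{equation}\label{height}
\Ht(g_z)\geq M^{-1}\max(|z|,|z|^{-1}).
\end{equation}

\subsection{Thickening the orbit}\label{thick}
Let $x\in F_S\subset\A$ be such that $u=1+x/\mu$ is an idele. Then $a(zu/\tau)n(\tau)=g_zn(x)a(u)a(\eta)$, and therefore
\begin{equation}\label{shift}
\chi(\tau)\mathcal{P}(\chi)=\int_{\Cl}\varphi\bigl(g_z\,n(x)a(u)\,a(\eta)\bigr)\chi(zu)\,d^{\times}z .
\end{equation}
We shall average over $x$ and over lower triangular matrices $\ell$. What makes the second average possible is that $\ell\mapsto a(\eta)^{-1}\ell a(\eta)$ multiplies the lower left entry by $\eta$, and $|\eta_v|_v\leq1$.

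First let $v\in S$ be finite, and write $X_v=(\N\p_v)^{\beta}$. Fix a sufficiently large integer $c_0$, depending on $F$ and $\varphi$. Define a group $K'_v$ and a set $\Omega_v\subset\oo_v$ as follows.
\begin{itemize}
\item[(a)] If $v\in S_0$, let $K_v'$ be the principal congruence subgroup of level $\p_v^{c_0}$, and let $\Omega_v=\p_v^m$ with $m=\lceil\beta/2\rceil+c_0$.
\item[(b)] If $v\notin S_0$ and $\beta\geq2$, let $K_v'=K_v$ and $\Omega_v=\p_v^m$ with $m=\lfloor\beta/2\rfloor$.
\item[(c)] If $v\notin S_0$ and $\beta\leq1$, let $K_v'=K_v$ and $\Omega_v=\{x\in\oo_v:1+x/\mu_v\in\oo_v^{\times}\}$.
\end{itemize}
Let $\omega_v$ be the measure of $\Omega_v$. Let $w_v$ be the indicator function of $\{h\in K'_v:h(0)\in\Omega_v\}$, normalized to have integral $1$. This set has measure $\asymp\omega_v$, and its elements are of the form $h=n(x)\ell$ with $x=h(0)$ and $\ell\in K_v'$ lower triangular. Since $\varphi$ is $K_v'$-invariant, the $v$-component of $n(x)a(u)$ in \eqref{shift} can be replaced by $h$. For $v\notin S$ we put $w_v=1_{K_v}$.

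At the archimedean places we use the identity
\[
\theta(0)=\int\theta(t)f_0(t)\,dt+\int\theta^{(5)}(t)f_1(t)\,dt\qquad(\theta\in C^{\infty}(\mathbb{R})).
\]
It holds for suitable $f_0,f_1\in C_c^3(\mathbb{R})$ of arbitrarily small support; one takes for $f_1$ a smooth truncation of $-\max(t,0)^4/24$. Apply it successively along a real basis of the lower triangular Lie algebra consisting of diagonal and nilpotent elements. This writes $\varphi(g)$ as a sum of $O(1)$ integrals
\[
\int\varphi_1\bigl(g\,a(\eta)^{-1}\ell\,a(\eta)\bigr)\prod_{v\mid\infty}f_v(\ell_v)\,d\ell .
\]
Here $\varphi_1$ is a derivative of $\varphi$ of bounded order times a scalar of modulus at most $1$, and the $f_v$ are fixed $C^3$-functions supported near the identity. Next we average $x_v$ against $X_v^{1/2}w_0(\eta_v^{-1/2}x_v)$, where $w_0\geq0$ is a fixed smooth function of integral $1$ supported near $0$. In the variable $h=n(x)a(u)\ell$, the two averages combine to a weight
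\begin{equation}\label{warch}
w_v(n(x)\ell)=X_v^{1/2}w_0(\eta_v^{-1/2}x)\,f_v^*(x,\ell),
\end{equation}
where $f_v^*$ has bounded derivatives up to order $3$. The support of $w_v$ lies in a fixed neighbourhood of the identity, which we may take as small as we wish. We put $\omega_v=X_v^{-1/2}$.

Let $w=\prod_v w_v$ and $\omega=\prod_{v\in S}\omega_v$. For $h\in\operatorname{supp}w$, let $u(h)$ be the idele with components $1+h_v(0)/\mu_v$ in $S$ and $1$ outside $S$. We have shown that $\chi(\tau)\mathcal{P}(\chi)$ is a sum of $O(1)$ expressions
\[
\mathcal{Q}(\chi)=\int_{\Cl}\int_{G(\A)}\varphi_1(g_zh\,a(\eta))\,w(h)\,\chi(zu(h))\,dh\,d^{\times}z,
\]
with $\varphi_1$ and $w$ independent of $\chi$. The support of $w$ lies in a fixed compact set, and
\begin{equation}\label{wnorm}
\|w\|_1\ll1,\qquad\|w\|_2^2\ll C^{\eps}\omega^{-1},\qquad|u(h)|\asymp1 .
\end{equation}

Since $\Ht(ga(\eta))\geq\Ht(g)/X$, the argument of $\varphi_1$ has height $\gg C^{-1}\max(|z|,|z|^{-1})$ by \eqref{height}. We may therefore restrict to $C^{-2}\leq|z|\leq C^2$ with an error $O(C^{-10})$. It is then enough to treat the part $\mathcal{Q}_Z(\chi)$ of $\mathcal{Q}(\chi)$ coming from one dyadic range $Z\leq|z|<2Z$. By duality, we have to prove for arbitrary complex numbers $c_\chi$ that
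\begin{equation}\label{goal}
\Bigl|\sum_{\chi\in\mathcal{R}}c_\chi\mathcal{Q}_Z(\chi)\Bigr|^2\ll C^{\eps}\min\bigl(\|c\|_2^2,\ M^{-1}\|c\|_2^2+X^{-1/2}\|c\|_1^2\bigr);
\end{equation}
note that $\|c\|_1^2\leq R\|c\|_2^2$. Put $D(z)=\sum c_\chi\chi(z)$. As $\mathcal{R}$ is well-spaced,
\begin{equation}\label{bessel}
\int_{|z|\asymp Z}|D(z)|^2\,d^{\times}z\ll\|c\|_2^2 .
\end{equation}
To see this, majorize the range of $\log|z|$ by a non-negative function whose Fourier transform is supported in $(-1,1)$. Since $\varphi_1$ is bounded, the first bound in \eqref{goal} follows at once.

\subsection{Two lemmas}
For $\gamma=(\gamma_{ij})\in G$ and $y\neq0$ we define
\[
\xi=\frac{\gamma_{12}\gamma_{21}}{\det\gamma},\qquad t_1=\frac{\gamma_{11}\gamma_{21}\,y}{\det\gamma},\qquad t_2=\frac{\gamma_{12}\gamma_{22}}{y\det\gamma}.
\]
Then $t_1t_2=\xi(\xi+1)$ and
\begin{equation}\label{sigma}
\sigma_\gamma(y):=\frac{\gamma(y)}{y\gamma'(y)}=2\xi+1+t_1+t_2 .
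\end{equation}
These quantities depend only on the image of $\gamma$ in $PGL_2$. They take the same values at $(a(z')^{-1}\gamma a(z),u)$ as at $(\gamma,zu)$.

Let $\mathcal{B}_v=\{h'h^{-1}:h,h'\in\operatorname{supp}w_v\}$ and $\mathcal{B}=\prod\mathcal{B}_v$, and write $b^*=g_1bg_1^{-1}$. For $v\in S$ and $\chi,\chi'\in\mathcal{X}^*$ consider the correlation
\[
J_v(b)=\int_{G(F_v)}w_v(h)\overline{w_v(bh)}\,\chi_v(u(h))\overline{\chi'_v(u(bh))}\,dh .
\]

\begin{lemma}\label{local}
For each $v\in S$ there are a set $\mathcal{U}_v\subset F_v^{\times}$ of at most three elements, all of absolute value $1$, and a set $\mathcal{V}_v\subset F_v^{\times}$ of multiplicative measure $O(\omega_v/M_v)$, with the following properties.

{\rm(i)} To each $b\in\mathcal{B}_v$ one can assign $u\in\mathcal{U}_v$ such that $b^*(u)\in\mathcal{V}_v$.

{\rm(ii)} For each pair $\chi,\chi'\in\mathcal{X}^*$ there is a function $k_v\geq0$ on $F_v$ such that, for all $b\in\mathcal{B}_v$ and with $u$ as in {\rm(i)},
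\[
|J_v(b)|\leq\omega_v^{-1}k_v(\sigma_{b^*}(u)),\qquad\int_{F_v}k_v(\sigma)\,d\sigma\ll X_v^{-1/2}.
\]
It is supported on $\oo_v^{\times}$ if $v$ is finite, and on $|\sigma|_v\asymp1$ otherwise.
\end{lemma}

The proof occupies Section \ref{sec5}. For the second lemma, let $\Xi$ be the set of $\xi\in F\setminus\{0,-1\}$ with $|\xi|_v\leq M_v^2$ at all finite places and $|\xi|_v\leq c_1M_v^2$ at the infinite places, $c_1$ being a large constant. Let $\mathcal{E}\subset\Cl$ be the image of
\[
\bigcup_{\xi\in\Xi}\Bigl\{t\in\A^{\times}:\ t\text{ and }\frac{\xi(\xi+1)}t\text{ are integral outside }S,\ \ \Bigl|t-\frac{\xi(\xi+1)}t\Bigr|_S<\frac1M\Bigr\}.
\]
Since $y\sigma_\gamma'(y)=t_1-t_2$, this is the neighbourhood of the degenerate points mentioned in the introduction.

\begin{lemma}\label{count}
{\rm(i)} The measure of $\mathcal{E}$ is $O(C^{\eps}/M)$.

{\rm(ii)} Let $\sigma\in F_S$ be a unit at the finite places and of size $\asymp1$ at the infinite ones, and put $\Delta_\xi(\sigma)=(\sigma-1)^2-4\xi\sigma$. Then
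\[
\sum_{\substack{\xi\in\Xi\\|\Delta_\xi(\sigma)|_S\geq M^{-2}}}|\Delta_\xi(\sigma)|_S^{-1/2}\ll C^{\eps}M .
\]
\end{lemma}

Granting both lemmas, we complete the proof of \eqref{goal}.

\subsection{The Cauchy--Schwarz inequality}
Regard $\mathcal{U}=\prod_{v\in S}\mathcal{U}_v$ as a set of $O(C^{\eps})$ ideles. Let $\mathcal{Z}$ be the set of classes $z$ with $Z\leq|z|<2Z$ such that $zu\notin\mathcal{E}$ for all $u\in\mathcal{U}$. The remaining classes in this range have measure $O(C^{\eps}/M)$. By \eqref{wnorm} and \eqref{bessel}, their contribution to $\sum c_\chi\mathcal{Q}_Z(\chi)$ is $O(C^{\eps}M^{-1/2}\|c\|_2)$, which is acceptable.

Put $f_z(h)=w(h)D(zu(h))$. The contribution of $\mathcal{Z}$ equals
\[
\int_{G(F)\backslash G(\A)}\varphi_1(ga(\eta))\,\Theta(g)\,dg,\qquad\Theta(g)=\int_{\mathcal{Z}}\sum_{\gamma\in G(F)}f_z(g_z^{-1}\gamma g)\,d^{\times}z .
\]
Let $H=\max(1,Z/M,1/(ZM))$. On the support of $\Theta$ we have $|\det g|\asymp Z/M$ and, by \eqref{height}, $\Ht(g)\gg H$. Iwasawa coordinates show that this set has measure $O(1/H)$. As $\varphi_1$ is bounded, \eqref{goal} will follow from
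\begin{equation}\label{theta}
\|\Theta\|_2^2\ll C^{\eps}\bigl(M^{-1}\|c\|_2^2+HX^{-1/2}\|c\|_1^2\bigr).
\end{equation}

Unfolding gives
\begin{equation}\label{unfold}
\|\Theta\|_2^2=\int_{\mathcal{Z}}\int_{\mathcal{Z}}\sum_{\gamma\in G(F)}\int_{G(\A)}f_z(h)\overline{f_{z'}(bh)}\,dh\,d^{\times}z\,d^{\times}z',\qquad b=g_{z'}^{-1}\gamma g_z .
\end{equation}
Only $b\in\mathcal{B}$ contribute. Since $\mathcal{B}$ lies in a fixed compact set, for given $z,z'$ each element of $PGL_2(F)$ has $O(1)$ contributing lifts $\gamma$. We sort the terms by double cosets modulo $a(F^{\times})$ in $PGL_2(F)$. As $b^*=a(z')^{-1}\gamma a(z)$, the condition $b\in\mathcal{B}$ has the following consequences.
\begin{enumerate}
\item For $v\notin S$ we have $b_v^*\in K_v$. Hence $\xi,t_1,t_2$, evaluated at $(\gamma,z_v)$, are integral. Moreover $z_v'$ is determined up to a unit by $z_v$ and the class of $\gamma$ in $PGL_2(F)$.
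\item For $v\in S$ the entries of $b_v^*=n(1)a(1/\mu_v)b_va(\mu_v)n(-1)$ have absolute value $O(M_v)$, and $|\det b_v^*|_v\asymp1$. The constants are $1$ if $v$ is finite. Hence $\xi\in\Xi\cup\{0,-1\}$.
\item There is $u\in\mathcal{U}$ with $\gamma(z_vu_v)/z_v'\in\mathcal{V}_v$ for all $v\in S$, by Lemma \ref{local}(i).
\end{enumerate}
By (1) and (3), for fixed $z$ and fixed $\gamma\in PGL_2(F)$,
\begin{equation}\label{zprime}
\text{the contributing $z'\in\A^{\times}$ have measure $O(C^{\eps}\omega/M)$.}
\end{equation}

\subsection{The double cosets}
There are three types, according to the number of vanishing entries of $\gamma$.

\emph{Two entries vanish.} These $\gamma$ form two cosets $a(F^{\times})\gamma_0$. Bound the inner integral in \eqref{unfold} by $\frac12(\|f_z\|_2^2+\|f_{z'}\|_2^2)$. By symmetry it suffices to consider the first summand. The sum over $a(F^{\times})$ unfolds the $z'$-integral to a subset of $\A^{\times}$. By \eqref{zprime}, \eqref{wnorm} and \eqref{bessel}, the contribution is
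\[
\ll C^{\eps}\frac{\omega}M\int_{\mathcal{Z}}\|f_z\|_2^2\,d^{\times}z\ll C^{\eps}M^{-1}\|c\|_2^2 .
\]

On all other double cosets $a(F^{\times})\times a(F^{\times})$ acts freely, so both $z$ and $z'$ unfold. Here we open the two sums over $\mathcal{R}$, apply Lemma \ref{local}(ii), and integrate over $z'$ by \eqref{zprime}. Put $k=\prod_{v\in S}k_v$ and $y=zu$. The pair $\chi,\chi'$ and the double coset of $\gamma$ then contribute
\begin{equation}\label{orbital}
\ll C^{\eps}\,\frac{|c_\chi c_{\chi'}|}M\,\mathcal{O}(\gamma),\qquad\mathcal{O}(\gamma)=\int k(\sigma_\gamma(y))\,d^{\times}y .
\end{equation}
The integral runs over the ideles $y$ with $|y|\asymp Z$ whose class is not in $\mathcal{E}$, and for which $t_1,t_2$ are integral outside $S$. To obtain \eqref{theta} we must show that $\sum\mathcal{O}(\gamma)\ll C^{\eps}MHX^{-1/2}$.

\emph{One entry vanishes.} There are four such double cosets. In each of them $\xi\in\{0,-1\}$, and exactly one of $t_1,t_2$ is non-zero. Call it $t$. Then $t\in F^{\times}y^{\pm1}$, so $|t|^{-1}\ll MH$, and $\sigma_\gamma(y)=\pm1+t$. Fix the components of $t$ in $S$. The remaining components define an integral ideal of norm $|t|_S/|t|\ll MH|t|_S$. The number of such ideals is $O(MH|t|_S)$. Hence
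\[
\mathcal{O}(\gamma)\ll MH\int_{F_S^{\times}}k(\pm1+t)\,|t|_S\,d^{\times}t\ll C^{\eps}MHX^{-1/2}.
\]

\emph{No entry vanishes.} These double cosets are parametrized by $\xi\neq0,-1$, and by (2) only $\xi\in\Xi$ occur. Use $t=t_1\in F^{\times}y$ as the variable of integration. The integral over the components outside $S$ counts the divisors of the prime-to-$S$ part of $\xi(\xi+1)$. This ideal has norm $|\xi(\xi+1)|_S\ll M^4$, so the count is $O(C^{\eps})$. Since the class of $t$ is not in $\mathcal{E}$, we have $|t-\xi(\xi+1)/t|_S\geq1/M$. At each $v\in S$ the map $t\mapsto\sigma=2\xi+1+t+\xi(\xi+1)/t$ is at most two-to-one, and
\[
\Bigl(t\frac{d\sigma}{dt}\Bigr)^2=\Bigl(t-\frac{\xi(\xi+1)}t\Bigr)^2=(\sigma-2\xi-1)^2-4\xi(\xi+1)=\Delta_\xi(\sigma).
\]
We change variables, note that $k$ does not depend on $\xi$, and apply Lemma \ref{count}(ii). The sum of $\mathcal{O}(\gamma)$ over these double cosets is
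\[
\ll C^{\eps}\int_{F_S}k(\sigma)\sum_{\substack{\xi\in\Xi\\|\Delta_\xi(\sigma)|_S\geq M^{-2}}}|\Delta_\xi(\sigma)|_S^{-1/2}\,d\sigma\ll C^{\eps}MX^{-1/2}.
\]
This proves \eqref{theta}, and with it Theorem \ref{thm4}, subject to the two lemmas.

\begin{proof}[Proof of Lemma \ref{count}]
An adelic box $\{x:|x_v-\lambda_v|_v\leq r_v\text{ for all }v\}$, with $r_v=1$ for almost all $v$, contains $O(1+\prod r_v)$ elements of $F$. Let $\lambda\in F_S$ be bounded at $S_0$ and integral elsewhere. We claim that
\begin{equation}\label{boxes}
\#\{\xi\in\Xi:r\leq|\xi-\lambda|_S<2r\}\ll C^{\eps}(1+r)\qquad(r\geq C^{-3}).
\end{equation}
To prove this, sort the $\xi$ by the value of $|\xi-\lambda_v|_v$ at the finite places of $S$ and by its dyadic size at the infinite ones. These values are $O(M_v^2)$, with constant $1$ outside $S_0$, and their product is at least $C^{-3}$. The number of possibilities is therefore at most a power of $\log C$ times the number of integral ideals supported in $S$ of norm $O(C^5)$. This is $O(C^{\eps})$ by Rankin's trick. Each possibility confines $\xi$ to a box with $\prod r_v\ll r$, and \eqref{boxes} follows. The set in \eqref{boxes} is empty unless $r\ll M^2$.

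For (ii) take $\lambda=(\sigma-1)^2/(4\sigma)$, so that $|\Delta_\xi(\sigma)|_S\asymp|\xi-\lambda|_S$. The assertion follows from \eqref{boxes}, because $(1+r)r^{-1/2}\ll M$ for $M^{-2}\ll r\ll M^2$.

For (i) fix $0<\theta<1$. Uniformly in $v$ and $\rho\in F_v^{\times}$ we have
\begin{equation}\label{sing}
\int_{F_v^{\times}}|t-\rho/t|_v^{-\theta}\,d^{\times}t\ll_\theta|\rho|_v^{-\theta/2}.
\end{equation}
Indeed, the zeros of $t-\rho/t$ are simple, so the integral converges. For each fixed $v$, scaling reduces \eqref{sing} to the finitely many square classes of $\rho$. For $v\notin S_0$, the range $|t|_v^2\neq|\rho|_v$ gives two geometric series. The remaining range gives at most $|\rho|_v^{-\theta/2}\int_{\oo_v^{\times}}|t^2-\rho_0|_v^{-\theta}d^{\times}t$ with a unit $\rho_0$, and this integral is $O_\theta(1)$ by Hensel's lemma.

Now majorize the last condition in the definition of $\mathcal{E}$ by $(M|t-\xi(\xi+1)/t|_S)^{-\theta}$, and use the divisor bound outside $S$ as before. The measure of $\mathcal{E}$ is
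\[
\ll C^{\eps}M^{-\theta}\sum_{\xi\in\Xi}|\xi(\xi+1)|_S^{-\theta/2}\leq C^{\eps}M^{-\theta}\sum_{\xi\in\Xi}\bigl(|\xi|_S^{-\theta}+|\xi+1|_S^{-\theta}\bigr).
\]
By the product formula $|\xi|_S,|\xi+1|_S\geq1$. Hence the last sum is $O(C^{\eps}M^{2(1-\theta)})$ by \eqref{boxes}, and we take $\theta=1-\eps$.
\end{proof}

\section{Hecke $L$-functions}\label{sec4}

It remains to establish Theorem \ref{thm3} for $\mathcal{L}(\chi)=L(1/2,\chi)^2$. The Eisenstein series with this period is unbounded, so Theorem \ref{thm4} does not apply to it. We construct a rapidly decreasing substitute, and recover the central value from its periods by a convexity argument.

\subsection{An incomplete Eisenstein series}
Put $\mathcal{G}_\lambda(r)=\exp(-\lambda\log^2r)$ for $r>0$. Let $\lambda-1$ be the number of archimedean places, so that the $\lambda$-fold multiplicative convolution of $\mathcal{G}_\lambda$ is a multiple of $\mathcal{G}_1$. Define
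\[
\kappa(r)=\mathcal{G}_\lambda(r)-\mathcal{G}_\lambda(e^{-2}r),\qquad\kappa_1(r)=\mathcal{G}_1(r)-\mathcal{G}_1(e^{-2}r).
\]
Both functions have integral $0$ against $dr/r$. Let $\Psi=\prod\Psi_v$ be the Schwartz function on $\A^2$ given by
\[
\Psi_v(y_1,y_2)=|y_1y_2|_v^{-1/2}\,W_v(y_1y_2)\,\mathcal{G}_\lambda(|y_1/y_2|_v)\qquad(v\mid\infty),
\]
by the indicator of $\oo_v^{\times}\times\oo_v^{\times}$ for finite $v\in S_0$, and by that of $\oo_v\times\oo_v$ for $v\notin S_0$. Put $\Phi(y_1,y_2)=\int_{\A}\Psi(y_1,x)\psi(xy_2)\,dx$, with the self-dual measure, and
\[
\varphi(g)=\int_{\Cl}\sum_{\mathbf{r}\in F^2}\Phi(t\,\mathbf{r}g)\,|t^2\det g|^{1/2}\kappa(|t^2\det g|)\,d^{\times}t .
\]
This function is invariant under $G(F)$ and the centre. It is right invariant under a compact open subgroup containing $K_v$ for all $v\notin S_0$. Poisson summation in the second coordinate gives
\begin{equation}\label{fourier}
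\varphi(n(x)a(y))=|y|^{1/2}\int_{\Cl}\sum_{r_1,r_2\in F}\Psi(r_1ty,r_2/t)\,\psi(r_1r_2x)\,\kappa(|t^2y|)\,d^{\times}t .
\end{equation}
The same formula holds at $n(x)a(y)k$ for $k$ in the maximal compact subgroup, with $\Psi$ replaced by a member of a compact family of Schwartz functions. The term $r_1=r_2=0$ integrates to zero. For $|y|\gg1$ and $r=|t^2y|$, both $|ty|$ and $|1/t|$ are at least $|y|^{1/2}(r+1/r)^{-1/2}$. The other terms therefore sum to $O_A(|y|^{-A}(r+1/r)^{A+1})$, and $\varphi\ll_A\Ht^{-A}$. A right derivative replaces $\Phi$ by another Schwartz function, or $\kappa$ by a multiple of $\frac12\kappa+r\kappa'$, which again has integral $0$. Thus $\varphi$ is rapidly decreasing.

In \eqref{fourier} itself, only the terms with $r_1r_2\neq0$ are present. Take $x=y\tau$ and unfold in the variables $y_1=r_1ty$, $y_2=r_2/t$. For $\Re s>1/2$ we find
\[
\mathcal{P}(\chi|\cdot|^s)=\int_{\A^{\times}}\int_{\A^{\times}}\Psi(y_1,y_2)\,\psi(\tau y_1y_2)\,\chi(y_1y_2)\,|y_1y_2|^{1/2+s}\kappa(|y_1/y_2|)\,d^{\times}y_1\,d^{\times}y_2 .
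\]
At the finite places of $S$ only units contribute, by \eqref{gauss} and the choice of $\Psi_v$. At an infinite place we use $y_1y_2$ and $y_2$ as variables, and the $y_2$-integral convolves $\kappa$ with $\mathcal{G}_\lambda$. Hence, for a fixed $c\neq0$,
\begin{equation}\label{Lambda}
\mathcal{P}(\chi|\cdot|^s)=c\,I(s)\Lambda(1/2+s,\chi),\qquad\Lambda(s,\chi)=\sum_{\mathfrak{a},\mathfrak{b}}\frac{\chi(\mathfrak{ab})}{(\N\mathfrak{ab})^s}\,\kappa_1\Bigl(\frac{\N\mathfrak{b}}{\N\mathfrak{a}}\Bigr).
\end{equation}
Here and below, ideals are integral and prime to $S$.

Denoting Mellin transforms by a tilde, we have for $1<\Re s<2$
\[
\Lambda(s,\chi)=\int_{(0)}\tilde\kappa_1(\nu)L^S(s-\nu,\chi)L^S(s+\nu,\chi)\,\frac{d\nu}{2\pi i}.
\]
Move the line to $\Re\nu=3$. A pole is crossed only if $\chi=|\cdot|^{it_0}$. Its residue is a multiple of $\tilde\kappa_1(s+it_0-1)\zeta_F^S(2s+2it_0-1)$, which is entire because $\tilde\kappa_1(0)=0$. So $\Lambda(s,\chi)$ is holomorphic and of polynomial growth in $\Re s>0$, and \eqref{Lambda} holds at $s=0$.

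Let $\mathcal{M}$ denote the right side of the bound in Theorem \ref{thm3}. By \eqref{Ilower} and Theorem \ref{thm4}, $\sum_{\chi\in\mathcal{R}}|\Lambda(1/2,\chi)|^2\ll\mathcal{M}$. Twisting by $|\cdot|^{it}$ preserves the spacing and changes each $C_v(\chi)$ by a factor $(2+|t|)^{O(1)}$. The twisted set is thus covered by $(2+|t|)^{O(1)}$ sets of type $\mathcal{X}^*$, in each of which $C$ and $M$ need only be changed by such a factor. Therefore
\begin{equation}\label{Lambdat}
\sum_{\chi\in\mathcal{R}}|\Lambda(1/2+it,\chi)|^2\ll(2+|t|)^{O(1)}\mathcal{M}.
\end{equation}

\subsection{The central value}
Since $R\ll\mathcal{M}$, Theorem \ref{thm3} follows from \eqref{Lambdat}, Cauchy--Schwarz and the next lemma.

\begin{lemma}
For $\chi\in\mathcal{X}^*$ we have
\[
|L(1/2,\chi)|^2\ll(\log C)^4(1+\mathcal{I}),\qquad\mathcal{I}=\int_{\mathbb{R}}e^{-t^2/4}|\Lambda(1/2+it,\chi)|\,dt .
\]
\end{lemma}

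\begin{proof}
For real $x$ put
\[
\mathcal{A}(x)=\sum_{\mathfrak{a}}\frac{\chi(\mathfrak{a})}{(\N\mathfrak{a})^{1/2}}\,\mathcal{G}_2(e^{-x}\N\mathfrak{a})=\sqrt{\frac\pi2}\int_{(1)}L^S(1/2+s,\chi)\,e^{s^2/8+xs}\,\frac{ds}{2\pi i}.
\]
The identity $\mathcal{G}_2(r)\mathcal{G}_2(r')=\mathcal{G}_1(rr')\mathcal{G}_1(r'/r)$ and Mellin inversion give
\begin{equation}\label{turan}
\mathcal{A}(x)^2-\mathcal{A}(x-1)\mathcal{A}(x+1)=\frac1{2\sqrt\pi}\int_{\mathbb{R}}e^{-t^2/4+2ixt}\Lambda(1/2+it,\chi)\,dt\ll\mathcal{I}.
\end{equation}
Let $x_0=2\log C$. We claim that
\begin{equation}\label{ends}
\mathcal{A}(x)\ll1\quad(x_0\leq|x|\leq x_0+1),\qquad\int_{-x_0}^{x_0}\mathcal{A}(x)\,dx=\sqrt{\frac\pi2}\,L^S(1/2,\chi)+O(1).
\end{equation}
At the negative end this is clear from the integral on $\Re s=1$. At the positive end we move to $\Re s=-1$, where $L^S(1/2+s,\chi)\ll C|s|^{O(1)}$ by the functional equation. The main term comes from $s=0$. If $\chi=|\cdot|^{it_0}$ there is a further residue $O(Ce^{-t_0^2/8})$, which is bounded because then $C\ll(2+|t_0|)^{O(1)}$.

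Let $x_1$ maximize $|\mathcal{A}(x)|\exp(x^2/x_0^2)$ on $|x|\leq x_0+1$. The weight is $\asymp1$, so $\mathcal{A}(x)\ll|\mathcal{A}(x_1)|$ on this interval. If $|x_1|\geq x_0$, then $\mathcal{A}(x_1)\ll1$. Otherwise, comparison with $x_1\pm1$ shows that
\[
|\mathcal{A}(x_1-1)\mathcal{A}(x_1+1)|\leq e^{-2/x_0^2}|\mathcal{A}(x_1)|^2,
\]
and \eqref{turan} yields $|\mathcal{A}(x_1)|^2\ll x_0^2\,\mathcal{I}$. The lemma now follows from \eqref{ends}, since $|L(1/2,\chi)|\asymp|L^S(1/2,\chi)|$.
\end{proof}

\section{A correlation estimate over local fields}\label{sec5}

We finish with the proof of Lemma \ref{local}. The place $v\in S$ is fixed, and we drop it from $\mu,\tau,\eta,\psi,\chi,\chi',\oo$ and $\p$. For $u=1+x/\mu$ we have
\begin{equation}\label{sigmab}
b^*(u)=1+\frac{b(x)}\mu,\qquad\sigma_{b^*}(u)=\frac{1+b(x)/\mu}{(1+x/\mu)\,b'(x)}.
\end{equation}
In most cases the phase of $J_v$ is given by
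\[
\vartheta(x)=\alpha\log(1+x/\mu)-\alpha'\log(1+b(x)/\mu),
\]
where $\alpha,\alpha'$ are the parameters of $\chi,\chi'$. With $\sigma_0=\alpha'/\alpha$, its derivative is
\begin{equation}\label{derivative}
\vartheta'(x)=\frac{\alpha}{\mu+x}\Bigl(1-\frac{\sigma_0}{\sigma_{b^*}(u)}\Bigr).
\end{equation}
The functions $k_v$ below are understood to be multiplied by a sufficiently large constant and restricted to the support stated in the lemma. Note that $|J_v(b)|\leq\|w_v\|_2^2\ll\omega_v^{-1}$. Hence a constant $k_v$ will do whenever $X_v$ is bounded.

\subsection{Archimedean places}
Put $Y=1/\eta\geq1$, so that $X_v=|Y|_v$. In this subsection $|\cdot|$ is the ordinary modulus. Every $b\in\mathcal{B}_v$ is close to the identity and satisfies $|b(0)|\leq\frac12Y^{-1/2}$. We may therefore take $\mathcal{U}_v=\{1\}$ and $\mathcal{V}_v=\{1+x/\mu:|x|\leq\frac12Y^{-1/2}\}$. By \eqref{sigmab}, $\sigma=\sigma_{b^*}(1)$ is close to $1$.

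Suppose that $X_v$ is large. Then so is $T_v$, and $|\alpha|,|\alpha'|\asymp\tau$. We have $bn(x)=n(b(x))\ell_b(x)$ with a lower triangular matrix $\ell_b(x)$ depending smoothly on $b$ and $x$. Insert \eqref{warch} and substitute $x=Y^{-1/2}x'$. This gives
\[
J_v(b)=X_v^{1/2}\iint A(x',\ell)\exp\bigl(i\Re\,\vartheta(Y^{-1/2}x')\bigr)\,dx'\,d\ell,
\]
where $A$ has bounded support and three bounded derivatives in $x'$. All derivatives of $\vartheta$ are $O(Y)$. So the phase differs from its linear Taylor polynomial at $x'=0$ by a function with bounded derivatives, which we absorb into $A$. By \eqref{derivative}, $|\vartheta'(0)|\asymp Y|\sigma-\sigma_0|$. Three integrations by parts show that we can take
\[
k_v(\sigma)=(1+Y^{1/2}|\sigma-\sigma_0|)^{-3}.
\]
Its integral is $O(X_v^{-1/2})$, both for $F_v=\mathbb{R}$ and for $F_v=\mathbb{C}$.

\subsection{Finite places}
Write $p=\N\p$, so that $X_v=p^\beta$. For $b\in\mathcal{B}_v\subset K_v'$ we have $|J_v(b)|\ll\omega_v^{-1}|j(b)|$, where
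\[
j(b)=\frac1{\omega_v}\int_{x\in\Omega_v,\ b(x)\in\Omega_v}\chi(1+x/\mu)\overline{\chi'(1+b(x)/\mu)}\,dx .
\]
We take $\mathcal{V}_v=1+\mu^{-1}\Omega_v$. If $x$ and $b(x)$ both lie in $\Omega_v$, then $b'(x)$ is a unit, and hence so is $\sigma_{b^*}(1+x/\mu)$. We go through the three cases of Section \ref{thick}.

In cases (a) and (b) we have $\Omega_v=\p^m$ with $m\geq1$. The matrix $b$ permutes the points of $\mathbb{P}^1(\oo/\p^m)$ and maps some element of $\Omega_v$ into $\Omega_v$. Hence $b(\Omega_v)=\Omega_v$, and we take $\mathcal{U}_v=\{1\}$ and $\sigma=\sigma_{b^*}(1)$. In case (a) we may assume that $\beta$ is large. On $1+\p^m$ we can then write $\chi(y)=\psi(\alpha\log y)$ with $|\alpha|_v=|\tau|_v$, and likewise for $\chi'$. Thus $j(b)$ is the mean of $\psi(\vartheta(x))$ over $\p^m$. By \eqref{sigmab} and \eqref{derivative}, $\vartheta'$ is a power series with coefficients in $\p^{-\beta}$, and
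\[
|\vartheta'(0)|_v=p^{\beta}|\sigma-\sigma_0|_v .
\]
For $x\in\p^m$, the term of degree $i\geq1$ in $\vartheta(x)$ has valuation at least
\begin{equation}\label{valuation}
im-\beta-\operatorname{ord}_v(i).
\end{equation}

\emph{Case} (a). If $c_0$ is large enough, \eqref{valuation} is non-negative for all $i\geq2$. The phase is then linear, and $j(b)=0$ unless $|\sigma-\sigma_0|_v\ll p^{m-\beta}\ll X_v^{-1/2}$. We let $k_v$ be the indicator of this ball.

\emph{Case} (b). Here $v$ is unramified over $\mathbb{Q}$, of residue characteristic at least $5$, and $\beta\leq2m+1$. So \eqref{valuation} is non-negative for $i\geq3$, and the phase is quadratic. If the quadratic term is integral on $\p^m$, then $j(b)=0$ unless $|\sigma-\sigma_0|_v\leq p^{m-\beta}$. If it is not, then $\beta=2m+1$. Translating $x$ by $\p^{m+1}$ shows that $j(b)=0$ unless $|\sigma-\sigma_0|_v\leq p^{-m}$. In that event $j(b)$ is a normalized quadratic Gau{\ss} sum over $\oo/\p$, of modulus $p^{-1/2}=p^{m-\beta/2}$. We can therefore take
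\[
k_v(\sigma)=1_{|\sigma-\sigma_0|_v\leq p^{m-\beta}}+p^{m-\beta/2}\,1_{|\sigma-\sigma_0|_v\leq p^{-m}},
\]
whose integral is at most $2p^{-\beta/2}$.

\emph{Case} (c). The set $\Omega_v$ omits at most two points of $\mathbb{P}^1(\oo/\p)$, and it contains $0,1,2$. Hence $b(x)\in\Omega_v$ for some $x\in\{0,1,2\}$. We take $\mathcal{U}_v=\{1,1+1/\mu,1+2/\mu\}$, assign $u=1+x/\mu$ to $b$, and put $\sigma=\sigma_{b^*}(u)$. For $\beta=0$ nothing more is needed, so let $\beta=1$.

We use Weil's bounds over the field with $p$ elements \cite[Theorems 11.11 and 11.23]{IK}. A Kloosterman sum with both coefficients non-zero has modulus at most $2p^{1/2}$. The sum of a multiplicative character of order $e>1$ over the values of a polynomial with $n$ distinct roots, not a constant times an $e$-th power, has modulus at most $(n-1)p^{1/2}$.

Suppose first that $M_v>1$. Then $\chi(1+x/\mu)=\psi(\alpha x/\mu)$ is a non-trivial additive character of $\oo/\p$, and the same holds for $\chi'$. If the lower left entry of $b$ is a unit, then $p\,j(b)$ is a Kloosterman sum up to a root of unity, and $j(b)\ll p^{-1/2}$. Otherwise $b$ is affine modulo $\p$ with slope $1/\sigma$, and $j(b)=0$ unless $\sigma\equiv\sigma_0\pmod\p$.

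Suppose next that $M_v=1$. Then $\chi,\chi'$ are non-trivial characters of $(\oo/\p)^{\times}$, and $(p-1)j(b)$ is the sum of $\chi(y)\overline{\chi'(b^*(y))}$ over this group. If the reduction of $b^*$ has a zero or a pole outside $\{0,\infty\}$, then $j(b)\ll p^{-1/2}$. Otherwise $b^*(y)\equiv cy^{\pm1}$ for a unit $c$, and $\sigma\equiv\pm1\pmod\p$.

In both situations we can take for $k_v$ the constant $p^{-1/2}$ plus the indicator of at most two residue classes modulo $\p$. Its integral is $O(p^{-1/2})$, and the proof of Lemma \ref{local} is complete. \hfill$\square$

\begin{thebibliography}{HKNM}

\bibitem[BM]{BM} V. Blomer, D. Mili\'cevi\'c, \emph{$p$-adic analytic twists and strong subconvexity}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 561--605.

\bibitem[Do]{Do} D. Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. \textbf{147} (1998), 357--390.

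\bibitem[FFT]{FFT} L. Flaminio, G. Forni, J. Tanis, \emph{Effective equidistribution of twisted horocycle flows and horocycle maps}, arXiv:1507.05147.

\bibitem[GLiQ]{GLiQ} Z. Gao, C. Li, Z. Qi, \emph{Hybrid Weyl subconvexity over imaginary quadratic fields}, arXiv:2608.05934.

\bibitem[GLuQ]{GLuQ} Z. Gao, S. Luo, Z. Qi, \emph{Hybrid Weyl-type bound for $p$-power twisted $GL(2)$ $L$-functions}, arXiv:2303.03744.

\bibitem[Go]{Go} A. Good, \emph{The square mean of Dirichlet series associated with cusp forms}, Mathematika \textbf{29} (1982), 278--295.

\bibitem[HKNM]{HKNM} A. Hamieh, H. Kadiri, N. Ng, G. Martin, \emph{Moments of $L$-functions problem list}, arXiv:2405.17800.

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The twelfth power moment of the Riemann-function}, Quart. J. Math. \textbf{29} (1978), 443--462.

\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, AMS Colloq. Publ. 53, 2004.

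\bibitem[Ja]{Ja} H. Jacquet, \emph{Sur un r\'esultat de Waldspurger}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{19} (1986), 185--229.

\bibitem[JL]{JL} H. Jacquet, R. P. Langlands, \emph{Automorphic forms on $GL(2)$}, Lecture Notes in Math. 114, 1970.

\bibitem[Ju]{Ju} M. Jutila, \emph{Lectures on a method in the theory of exponential sums}, Tata Institute, 1987.

\bibitem[JM]{JM} M. Jutila, Y. Motohashi, \emph{Mean value estimates for exponential sums and $L$-functions: a spectral theoretic approach}, J. Reine Angew. Math. \textbf{459} (1995), 61--87.

\bibitem[Me]{Me} T. Meurman, \emph{The mean twelfth power of Dirichlet $L$-functions on the critical line}, Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes \textbf{52} (1984).

\bibitem[MZ]{MZ} X. Miao, H. Zhang, \emph{Sixth and twelfth moments of Dirichlet $L$-functions in prime power moduli}, arXiv:2611.24820.

\bibitem[MV]{MV} P. Michel, A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES \textbf{111} (2010), 171--271.

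\bibitem[MW]{MW} D. Mili\'cevi\'c, D. White, \emph{Twelfth moment of Dirichlet $L$-functions to prime power moduli}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{22} (2021), 1879--1898.

\bibitem[Mo]{Mo} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. 227, 1971.

\bibitem[MS]{MS} R. Munshi, S. K. Singh, \emph{Weyl bound for $p$-power twist of $GL(2)$ $L$-functions}, Algebra Number Theory \textbf{13} (2019), 1395--1413.

\bibitem[Nu]{Nu} R. M. Nunes, \emph{The twelfth moment of Dirichlet $L$-functions with smooth moduli}, arXiv:1802.05180.

\bibitem[PC]{PC} A. Pearce-Crump, \emph{The sixth moment of a degree two $L$-function of arbitrary level}, arXiv:2609.39706.

\bibitem[Sa]{Sa} P. Sarnak, \emph{Fourth moments of Gr\"ossencharakteren zeta functions}, Comm. Pure Appl. Math. \textbf{38} (1985), 167--178.

\bibitem[Ve]{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

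\bibitem[Ya]{Ya} L. Yang, \emph{Relative trace formula and twisted $L$-functions: the Burgess bound}, preprint, 2023.

\end{thebibliography}

\end{document}
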